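\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cA}{\mathcal A}
\newcommand{\Mon}{\mathrm{Mon}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title{Modular forms of\\ a hyperk\"ahler manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that any compact irreducible hyperk\"ahler manifold of dimension $2n$ with $b_2\geq 7$ gives rise to $n$ weakly holomorphic modular forms, of weights $1-2k-b_2/2$, $1\leq k\leq n$. They measure the failure of formality in families, and their poles record the change of the cup product across the walls of the K\"ahler cone. For K3 surfaces one obtains the Yau--Zaslow series $1/\Delta$. For their Hilbert schemes the last form is Oberdieck's series counting rational curves.

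As a consequence, the birational contractions occurring in one deformation class are tied to each other by linear relations, and to the second Betti number by an inequality which is sharp for K3 surfaces.
\end{abstract}

\section{Introduction}

The product of two harmonic forms is rarely harmonic. Merkulov \cite{Me} organized this defect into a strong homotopy algebra and wrote down its higher products. For a single compact K\"ahler manifold they contain no homotopical information, by the formality theorem \cite{DGMS}. For a family $E\to B$ the situation is different: the cup product of $E$ differs from that of the fibres by terms with coefficients in the cohomology of $B$, and in general they cannot be removed \cite{Vo}. These terms are characteristic classes, and one would like to know what they are.

We answer this question in degree two for hyperk\"ahler manifolds $X$ of arbitrary, possibly unknown, deformation type with $b_2\geq 7$. The answer is that {\em they are modular forms}.

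The geometric content is the following. The K\"ahler cones of the deformations of $X$ are bounded by walls $\beta^\perp$, where $\beta$ is proportional to the class of an extremal rational curve. Crossing a wall amounts to a flop of a one-parameter family of deformations. The flop changes the top self-intersection of a class $a\in H^2(X)$ by a polynomial $J_\beta(a)$ of degree $2n+1$, whose spherical harmonic components give numbers $m_1(\beta),\ldots,m_n(\beta)$. These numbers are determined by the geometry of one contraction. Nevertheless our main result, Theorem~\ref{main}, says that for each $k$ there is a single vector valued modular form $F_k$ of weight $1-2k-b_2/2$ whose Fourier coefficients satisfy
$$
m_k(\beta)=\sum_{d\geq 1}d^{2k+1}c_k(d\beta)
$$
for all $\beta$ at once. (If the monodromy group is small, the left hand side is first averaged over finitely many translates of $\beta$.) We also prove that $J_\beta$ never vanishes on a wall, and that the averaging cannot destroy it.

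Modularity is a strong constraint. On the Hilbert square of a K3 surface, for example, the flop of a plane determines the polynomials of both divisorial contractions. In general it forces some wall to be very negative. If $H^2(X,\Z)$ is even and contains two hyperbolic planes, as in all known examples, and if there are any walls, then one of them has a primitive class of square at most $-(b_2+2)/12$. This inequality is of a different kind from the recent bounds on $b_2$ in terms of the dimension \cite{FWZ}, which rest on Lagrangian fibrations.

Modular forms have entered hyperk\"ahler geometry before as generating series of curves on Hilbert schemes \cite{Ob} and as Noether--Lefschetz series of polarized families \cite{MP}. In physics, $1/\Delta$ appears in exact formulae for string amplitudes on K3 surfaces \cite{LSWY}. Our construction needs no model of $X$ and no count of curves, yet it reproduces the series of \cite{Ob}. It is therefore natural to regard $F_n$ as the Yau--Zaslow series of an arbitrary $X$. We do not prove that its non-polar coefficients count curves in general, nor that every $X$ has a wall.

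Section 2 fixes notation for special cycles and modular forms. Section 3 computes the second cohomology of the complement of an arithmetic arrangement of walls. Section 4 applies this to hyperk\"ahler manifolds.

\section{Special cycles and modular forms}

Let $V$ be a rational vector space with a symmetric form $(\ ,\ )$ of signature $(3,b-3)$, and put $q(a)=(a,a)$. Let $G$ be the identity component of $SO(V_\R)$ and $D=G/K$ the space of positive 3-planes $P\subset V_\R$. We fix an orientation of the tautological bundle on $D$. For $x\in V$ with $q(x)<0$ set
$$
D_x=\{P\in D:\ P\perp x\}.
$$
This submanifold has codimension 3. It is the zero set of the section $P\mapsto (x,\cdot)|_P$ of the dual tautological bundle, and so it is co-oriented. Replacing $x$ by $-x$ reverses the co-orientation.

Let $\cH^\ell$ be the space of complex polynomials of degree $\ell$ on $V$ which are harmonic for $q$. Then $\Sym^\ell V_\C^*=\bigoplus_j q^j\cH^{\ell-2j}$. Denote by $h_\ell(x)$ the component in $\cH^\ell$ of the polynomial $a\mapsto (x,a)^\ell$. By the classical branching rule, the $\cH^\ell$ are the only irreducible representations of $SO(V_\C)$ with a non-zero vector fixed by $SO(x^\perp)$, and in $\cH^\ell$ the fixed vectors are the multiples of $h_\ell(x)$.

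Let $M\subset V$ be an even lattice of full rank, $M^\vee$ its dual, and $\rho_M$ the Weil representation of $Mp_2(\Z)$ on $\C[M^\vee/M]$. A {\em weakly holomorphic modular form} for $\rho_M$ is holomorphic on the upper half plane and has an expansion
$$
F(\tau)=\sum_{\gamma\in M^\vee/M}\ \sum_{r\in q(\gamma)/2+\Z}c(r,\gamma)\,e^{2\pi i r\tau}\,{\bf e}_\gamma
$$
with finitely many terms having $r<0$. These terms form its {\em principal part}. In negative weight the principal part determines $F$. The {\em type} of a vector $x\in M^\vee$ is the pair $(q(x)/2,\,x+M)$, and we write $c(x)$ for the coefficient attached to the type of $x$.

\section{A modular form attached to a cohomology class}

Write $U$ for the hyperbolic plane. Throughout this section we impose the following

\begin{assumption}\label{ass}
One has $b\geq 7$, the lattice $M$ contains $U\oplus U$, and $\Gamma\subset G$ is the group of isometries of $M$ acting trivially on $M^\vee/M$. The set $\cW=-\cW$ is a $\Gamma$-invariant set of primitive vectors of $M^\vee$ whose squares are negative and bounded.
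\end{assumption}

By Eichler's criterion \cite[Prop.~3.3]{GHS}, two primitive vectors of $M^\vee$ of the same type are $\Gamma$-equivalent. Every pair $(r,\gamma)$ with $r\in q(\gamma)/2+\Z$ is the type of a primitive vector. Indeed, one can represent $\gamma$ by a vector orthogonal to $U$ and add $e+jf$, where $e,f$ is the standard basis of $U$ and $j\in\Z$.

The submanifolds $D_\beta$, $\beta\in\cW$, form a locally finite arrangement. Let $D_\cW\subset D$ be its complement. For a representation $W$ of $SO(V_\C)$ and an equivariant class $\kappa\in H^2_\Gamma(D_\cW;W)$ define
$$
\Res_\beta\,\kappa\in W
$$
to be the value of $\kappa$ on a small 2-sphere linking $D_\beta$ at a general point. We put $\Res_\beta\,\kappa=0$ for $\beta\notin\cW$.

\begin{lemma}\label{L2}
Let $W$ be irreducible and non-trivial. Then $H^2(\Gamma;W)=0$, and every non-zero square integrable harmonic $W$-valued 3-form on $\Gamma\backslash D$ has a non-zero class in $H^3(\Gamma;W)$.
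\end{lemma}

\pf We use two theorems of Franke \cite[Theorems 18 and 14]{Fr}, in the same way as \cite{Gr,LS}. The first says that $H^*(\Gamma;W)=H^*(\mathfrak g,K;\mathfrak A\otimes W)$, where $\mathfrak A$ is the space of automorphic forms with the generalized infinitesimal character of $W^*$. Let $\mathfrak A_2\subset\mathfrak A$ be the square integrable ones. By the second, $\mathfrak A/\mathfrak A_2$ has a finite filtration whose quotients are sums of direct summands of modules
$$
\mathrm{Ind}_Q^G\left(\Pi\otimes e^\lambda\otimes \Sym\,\mathfrak a_Q^*\right).
$$
Here $Q$ is a proper rational parabolic subgroup, $\Pi$ lies in the discrete spectrum of its Levi factor, and $\mathrm{Re}\,\lambda$ is in the closed positive chamber. Let $\mu$ be the highest weight of $W$ and $\rho$ the half sum of positive roots. By \cite[III.3.3]{BW}, such a module has cohomology with coefficients in $W$ in degree $i$ only if
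\begin{equation}\label{kostant}
\lambda=-w(\mu+\rho)|_{\mathfrak a_Q}
\end{equation}
for an element $w$ of the Weyl group of length at most $i$.

Write $\mu+\rho=(x_1,x_2,\ldots)$ in the standard coordinates, so that $x_1>|x_j|$ for $j>1$. The root system is $B_s$ with $s\geq3$ or $D_s$ with $s\geq4$. If $w$ has length at most 2, then at most one of the first three coordinates of $w(\mu+\rho)$ is non-positive, and such a coordinate is preceded by $x_1$. So the sum of the first $j$ coordinates is positive for $j=1,2,3$. On the other hand $Q$ stabilizes an isotropic subspace of some dimension $j\leq3$, and $\mathrm{Re}\,\lambda$ is non-negative on the corresponding coweight. This contradicts (\ref{kostant}).

Hence $H^i(\mathfrak g,K;\mathfrak A_2\otimes W)\to H^i(\Gamma;W)$ is bijective for $i\leq2$ and injective for $i=3$. Its source is the space of square integrable harmonic $i$-forms \cite{BG}. This space vanishes for $i=2$, because the trivial representation has no cohomology with coefficients in $W$, and the other unitary representations of $G$ have none below degree 3 \cite[\S8]{VZ}. $\Box$

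\bigskip

Fix $\ell\geq1$. For $r<0$ consider the class of a locally finite $\Gamma$-invariant cycle,
$$
Z(r,\gamma)=\sum_{x\ \mathrm{of\ type}\ (r,\gamma)}[D_x]\otimes h_\ell(x)\ \in\ H^3(\Gamma;\cH^\ell).
$$

\begin{lemma}\label{relations}
Let $c(r,\gamma)$, $r<0$, be a finitely supported function with $c(r,-\gamma)=(-1)^{\ell+1}c(r,\gamma)$. Then $\sum c(r,\gamma)Z(r,\gamma)=0$ if and only if $c$ is the principal part of a weakly holomorphic form of weight $2-\ell-b/2$ for $\rho_M$.
\end{lemma}

\pf Let $S$ be the space of cusp forms of weight $\ell+b/2$ for the dual of $\rho_M$, and denote the Fourier coefficients of $g\in S$ by $a_g$. By Borcherds' criterion \cite[Theorem 3.1]{Bo}, with the constant term left free, $c$ is a principal part if and only if
\begin{equation}\label{serre}
\sum c(r,\gamma)\,a_g(-r,\gamma)=0\qquad\mbox{for all }g\in S.
\end{equation}

Funke and Millson \cite{FM}, extending the work of Kudla and Millson, constructed a theta series $\theta(\tau)$ for the lattice $(M,-q)$. It has weight $\ell+b/2$ and takes values in closed 3-forms on $\Gamma\backslash D$ with coefficients in $\Sym^\ell V_\C^*$. Up to a non-zero factor, the class of its $\cH^\ell$-component is
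$$
\Theta=\sum_{r<0,\,\gamma}Z(r,\gamma)\,e^{-2\pi i r\tau}{\bf e}_\gamma\ \in\ H^3(\Gamma;\cH^\ell)\otimes S.
$$
So the relation among the cycles is equivalent to (\ref{serre}) for $g$ in the span of the components of $\Theta$. It remains to show that this span is all of $S$.

Let $g\neq0$ and consider the Petersson product $\Lambda(g)=\langle\theta,g\rangle$, a closed 3-form. Metzler and Zuffetti proved that $\Lambda$ is injective when the lattice contains $U\oplus U$ (\cite[Theorem 1.1]{MZ}, in its version for the Funke--Millson twist). Thus $\Lambda(g)\neq0$. By Weil's convergence criterion, $\Lambda(g)$ is square integrable when $b$ exceeds the Witt index by more than 3; see \cite[Prop.~4.1]{BF}. This holds since $b\geq7$.

In the Weil representation the Casimir operators of $G$ and $SL_2$ agree up to an additive constant, and lowest weight $\ell+b/2$ corresponds to the Casimir eigenvalue $C_\ell=\ell(\ell+b-2)$ of $\cH^\ell$. By Kuga's formula \cite[II.2]{BW}, the component of $\Lambda(g)$ in $q^j\cH^{\ell-2j}$ is an eigenform of the Laplacian with eigenvalue $C_{\ell-2j}-C_\ell$. For $j>0$ this number is negative, so the component vanishes. Therefore $\Lambda(g)$ is a non-zero harmonic $\cH^\ell$-valued form. By Lemma~\ref{L2} its class $\langle\Theta,g\rangle$ is non-zero. So no $g\neq0$ is orthogonal to all components of $\Theta$. $\Box$

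\begin{theorem}\label{H2}
Let $W$ be a non-trivial irreducible representation of $SO(V_\C)$. Under Assumption~\ref{ass}, the group $H^2_\Gamma(D_\cW;W)$ vanishes unless $W=\cH^\ell$ for some $\ell\geq1$. For every $\kappa\in H^2_\Gamma(D_\cW;\cH^\ell)$ there is a unique weakly holomorphic form $F$ of weight $2-\ell-b/2$ for $\rho_M$ such that
\begin{equation}\label{res}
\Res_\beta\,\kappa=\Big(\sum_{d\geq1}d^{\ell}c(d\beta)\Big)\,h_\ell(\beta)
\end{equation}
for all primitive $\beta\in M^\vee$ of negative square. The map $\kappa\mapsto F$ is an isomorphism onto the space of forms for which the sum in (\ref{res}) vanishes whenever $\beta\notin\cW$.
\end{theorem}

\pf Two distinct members of the arrangement are disjoint or meet in codimension 6. Hence $H^i(D,D_\cW)$ vanishes for $i<3$, and $H^3(D,D_\cW)$ is the product of the lines spanned by their Thom classes. Since $H^2(\Gamma;W)=0$, the equivariant sequence of the pair reads
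$$
0\longrightarrow H^2_\Gamma(D_\cW;W)\stackrel{\Res}{\longrightarrow}R\longrightarrow H^3(\Gamma;W).
$$
Here $R$ is the space of $\Gamma$-equivariant odd functions $\beta\mapsto v_\beta$ from $\cW$ to $W$. Up to sign, the last map sends $v$ to $\frac12\sum_\beta[D_\beta]\otimes v_\beta$.

The stabilizer of $\beta$ in $\Gamma$ is Zariski dense in $SO(\beta^\perp)$ by Borel's density theorem. So $R=0$ unless $W=\cH^\ell$, and in that case $v_\beta=m(\beta)h_\ell(\beta)$. Extend $m$ by zero outside $\cW$. By Eichler's criterion it is a finitely supported function $m(r,\gamma)$ of the type, and $m(r,-\gamma)=(-1)^{\ell+1}m(r,\gamma)$. The equations
$$
m(r,\gamma)=\sum_{d\geq1}d^\ell c(d^2r,d\gamma),\qquad r<0,
$$
are triangular. They give a bijection between finitely supported functions $m$ and $c$ with this symmetry. Since $h_\ell(d\beta)=d^\ell h_\ell(\beta)$, we have
$$
\sum_\beta m(\beta)\,[D_\beta]\otimes h_\ell(\beta)=\sum_{r,\gamma}c(r,\gamma)Z(r,\gamma).
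$$
The theorem now follows from Lemma~\ref{relations}. $\Box$

\bigskip

Theorem~\ref{H2} is a counterpart in signature $(3,b-3)$ of Bruinier's converse theorem for Borcherds products \cite{Br}, with $\kappa$ in the role of the logarithmic derivative of the product. The idea of deducing such a statement from the injectivity of a theta lift is taken from \cite{Br,BF}.

\section{Modular forms of a hyperk\"ahler manifold}

\paragraph{4.1. Periods and walls: a brief overview.}
Let $X$ be a compact irreducible hyperk\"ahler manifold of complex dimension $2n$ with $b=b_2(X)\geq7$. The space $V=H^2(X,\Q)$ carries the Beauville--Bogomolov form $q$, of signature $(3,b-3)$, and
\begin{equation}\label{fujiki}
\int_X a^{2n}=c_X\,q(a)^n,\qquad c_X>0.
\end{equation}
We use $q$ to identify $H_2(X,\Q)$ with $V$. For these facts and the Torelli theorems see \cite{Hu,Ma1}.

Fix a component of the Teichm\"uller space of hyperk\"ahler metrics of volume one on $X$. Let $\mathcal G$ be the group of diffeomorphisms preserving it. The image $\Mon$ of $\mathcal G$ has finite index in $O(H^2(X,\Z))$. The period of a metric is the oriented 3-plane with basis $(\mathrm{Re}\,\sigma,\mathrm{Im}\,\sigma,\omega)$, where $\sigma$ is the holomorphic symplectic class and $\omega$ the K\"ahler class. Amerik and Verbitsky \cite{AV1} proved that the period map identifies the component with
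$$
D^\circ=D\setminus\bigcup_\beta D_\beta ,
$$
where $\beta$ runs over the {\em wall classes} (called MBM classes there). Those of type $(1,1)$ cut the positive cone into chambers, one of which is the K\"ahler cone. Primitive integral wall classes have bounded squares \cite{AV2}.

\paragraph{4.2. The cup product in a family.}
Let $\pi:E\to B$ be a bundle with fibre $X$ and structure group $\mathcal G$. Consider its Leray spectral sequence with coefficients in the local system of algebras $\Sym\,V^*$, and the tautological element $u\in H^0(B;V^*\otimes R^2\pi_*\Q)$. Since $H^1(X)=0$, the only differential which can be non-zero on $u$ is $d_3u\in H^3(B;V^*)$. No differential enters the top row, so $u^{2n+1}=0$ and (\ref{fujiki}) give
$$
q^n\cdot d_3u=0\quad\mbox{in }H^3(B;\Sym^{2n+1}V^*).
$$
As $q^nV^*$ is a direct summand of $\Sym^{2n+1}V^*$, we get $d_3u=0$. Thus $u$ lifts to a class $\tilde u\in H^2(E;V^*)$. Write
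$$
\pi_*\big(\tilde u^{2n+1}\big)=\sum_{k=0}^n q^{n-k}\kappa_k,\qquad \kappa_k\in H^2(B;\cH^{2k+1}).
$$
Two lifts differ by a class $\lambda\in H^2(B;V^*)$, and this changes the left hand side by $(2n+1)c_Xq^n\lambda$. Therefore $\kappa_1,\ldots,\kappa_n$ are characteristic classes. They vanish if $R\pi_*\Q$ splits compatibly with the cup product, so they obstruct the formality of the family.

Let $\mathcal M$ be the space of metrics lying over our component. The kernel of $\mathcal G\to\Mon$ acts on $\mathcal M$ with quotient $D^\circ$. The stabilizers are finite groups of isometries, and there are slices by Ebin's theorem. Hence $H^*_{\mathcal G}(\mathcal M;W)=H^*_{\Mon}(D^\circ;W)$, and we obtain universal classes
$$
\kappa_k\in H^2_{\Mon}(D^\circ;\cH^{2k+1}),\qquad 1\leq k\leq n.
$$
(For K3 surfaces, characteristic classes were studied on the moduli space of metrics in \cite{Gi}.) As in the proof of Theorem~\ref{H2}, the residue at a wall class has the form
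$$
\Res_\beta\,\kappa_k=m_k(\beta)\,h_{2k+1}(\beta).
$$
We put $m_k(\beta)=0$ if $\beta$ is not a wall class.

These numbers can be collected in one polynomial. There is a unique
$$
J_\beta(a)=\sum_{j=1}^n u_j(\beta)\,(\beta,a)^{2j+1}q(a)^{n-j}
$$
congruent to $\sum_k m_k(\beta)q^{n-k}h_{2k+1}(\beta)$ modulo $q^nV^*$. The passage from the $u_j$ to the $m_k$ is triangular: $m_k$ equals $u_k$ plus a combination of the $u_j$ with $j>k$. If $E$ is a family over the sphere linking $D_\beta$ and $a\mapsto\tilde a$ is any linear lift of $V$ to $H^2(E)$, then by construction
\begin{equation}\label{J}
\int_E\tilde a^{2n+1}\equiv J_\beta(a)\pmod{q^nV^*}.
\end{equation}

\paragraph{4.3. The polynomial of a wall.}
We next describe this family in holomorphic terms. The construction is that of Huybrechts for birational manifolds \cite[\S4]{Hu}; such families over $S^2$ appear also in \cite{Lo}.

Let $\beta$ be a wall class. Choose $L\in\beta^\perp\subset V$ with $q(L)>0$, and a very general period $\sigma_0$ orthogonal to $L$ and $\beta$. Changing the sign of $L$ if necessary, we may assume that $(\mathrm{Re}\,\sigma_0,\mathrm{Im}\,\sigma_0,L)$ is positively oriented. This plane lies on $D_\beta$ and on no other wall. Choose a holomorphic family of periods $\sigma_z\perp L$ over a small disc $\mathbb D$, with $(\beta,\sigma_z)=z$. Let $\beta_z$ be the component of $\beta$ orthogonal to $\mathrm{Re}\,\sigma_z$ and $\mathrm{Im}\,\sigma_z$. For small rational $\epsilon>0$ the planes
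$$
\langle \mathrm{Re}\,\sigma_z,\ \mathrm{Im}\,\sigma_z,\ L-t\beta_z\rangle,\qquad z\in\mathbb D,\ |t|\leq\epsilon,
$$
form a positively oriented 3-ball transversal to $D_\beta$, which meets the walls only at its centre.

At $t=\pm\epsilon$, the complex structures with periods $\sigma_z$ give two holomorphic maps from $\mathbb D$ to the marked moduli space. They agree for $z\neq0$ by the local Torelli theorem. Pulling back the universal family \cite{Ma2}, we get smooth families $\cX^\pm\to\mathbb D$, identified over $\mathbb D\setminus0$. The family $E$ is obtained by gluing $\cX^+$ along the boundary to $\cX^-$ with its orientation reversed.

The classes $L\mp\epsilon\beta$ are ample on the central fibres $X^\pm$. The class $L$ is nef and big on $X^\pm$ but not ample, and it is ample on the other fibres. By base point freeness and Kawamata--Viehweg vanishing, after shrinking $\mathbb D$, a multiple of $L$ contracts $\cX^\pm$ to a normal family $\cY^\pm$ which is projective over $\mathbb D$. The identification over $\mathbb D\setminus0$ is bimeromorphic over $\mathbb D$, because the space of polarized isomorphisms is quasi-finite over $\mathbb D$ and is compactified by a relative Hilbert scheme. Both $\cX^\pm$ are smooth over $\mathbb D$ with trivial canonical bundle, so this bimeromorphic map is an isomorphism in codimension one. It identifies the section rings of $L$, and we obtain a flop
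$$
\cX^+\stackrel{f^+}{\longrightarrow}\cY\stackrel{f^-}{\longleftarrow}\cX^- .
$$

The maps $f^\pm$ are small, so they fail to be isomorphisms exactly over $Z=\mathrm{Sing}\,\cY$. This non-empty set is also the singular locus of the central fibre of $\cY$, which is a symplectic variety. By \cite[Theorem 2.3 and Lemma 2.11]{Ka},
$$
\dim Z=2n-2k\quad\mbox{for some }1\leq k\leq n,
$$
and the fibres of $f^\pm$ over general points of the largest components of $Z$ have dimension at most $k$. We call $k$ the {\em index} of the wall. A divisorial contraction has index 1, and the contraction of a Lagrangian $\PP^n$ has index $n$.

\begin{lemma}\label{sign}
For a wall of index $k$ one has $u_j(\beta)=0$ for $j<k$, and $(-1)^{k+1}u_k(\beta)>0$.
\end{lemma}

\pf The open set $\mathcal U=\cY\setminus Z$ has complement of complex codimension at least 2 in both $\cX^\pm$. So $H^1(\mathcal U)=0$ and $H^2(\cX^\pm)=H^2(\mathcal U)=V$. Each $a\in V$ therefore extends uniquely to the homotopy pushout $T$ of $\cX^+\leftarrow\mathcal U\to\cX^-$. We take for $\tilde a$ its pullback by the natural map $E\to T$. The class $\tilde L$ comes from an ample class on $\cY$.

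Let $A=L-\epsilon\beta$, so that $(\beta,A)>0$. To compute $\int_E\tilde L^{i}\tilde A^{2n+1-i}$, cut $\cY$ by $i$ general members of a very ample multiple of $L$. Let $\cV$ be the intersection and $\cV^\pm\subset\cX^\pm$ its smooth preimages. The integral is a positive multiple of the value of $\tilde A^{2n+1-i}$ on the cycle $\cV^+-\cV^-$ in $T$.

If $i>2n-2k$, then $\cV\subset\mathcal U$ and this cycle is null-homologous. If $i=2n-2k$, then $\cV$ has dimension $2k+1$ and meets $Z$ in a non-empty finite set of general points $y$. The cycle is homologous to a sum of local cycles, each formed by the two preimages of a small neighbourhood of $y$ in $\cV$. We claim that $\tilde A^{2k+1}$ has sign $(-1)^{k+1}$ on each of them.

Work over a small Stein neighbourhood of $y$ in $\cY$, and replace $A$ by a positive multiple when needed. Since $R^jf^+_*\mathcal O=0$ for $j>0$, the class $A$ is represented there by a holomorphic line bundle $\cA$ on $\cX^+$, and $\cA$ is $f^+$-ample. Its strict transform on $\cX^-$, also denoted $\cA$, again has class $A$. Its inverse is $f^-$-ample, since $L+\epsilon\beta$ is ample on $X^-$. The two bundles together represent $\tilde A$, because the common open set has $H^1=0$ locally as well.

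Choose sections $s_0,\ldots,s_k$ of $\cA$ without common zeros on $(f^+)^{-1}(y)$, and sections $s'_0,\ldots,s'_k$ of $\cA^{-1}$ without common zeros on $(f^-)^{-1}(y)$. After shrinking, $s$ has no zeros on the plus side and $s'$ has none on the minus side. By Hartogs' theorem both are defined on both sides. Moreover $s'$ vanishes on $(f^+)^{-1}(y)$, where $\cA$ is ample. The functions $s_is'_j$ thus define a map of germs
$$
\varphi:(\cV,y)\longrightarrow(C,0),
$$
where $C$ is the cone of square matrices of size $k+1$ and rank at most one. Away from $y$ neither $s$ nor $s'$ vanishes, so $\varphi^{-1}(0)=\{y\}$. As $C$ is irreducible of dimension $2k+1$, the map $\varphi$ is finite of some degree $e\geq1$.

Let $\C^*$ act on $\C^{k+1}\times\C^{k+1}$ with weights $1$ and $-1$. The two small resolutions of $C$ are $C^+=\{s\neq0\}/\C^*$ and $C^-=\{s'\neq0\}/\C^*$. The pair $(s,s')$ lifts $\varphi$ to maps $\cV^\pm\to C^\pm$, under which $\cA$ is the pullback of the line bundle of weight one. Our local number is therefore $e$ times the corresponding number for $C$. The local cycle for $C$ is $S^{4k+3}/S^1$, with halves $|s|\geq|s'|$ and $|s|\leq|s'|$. The map $(s,s')\mapsto[s:\overline{s'}]$ identifies it with $\PP^{2k+1}$ and the line bundle with $\mathcal O(1)$. It changes the orientation by $(-1)^{k+1}$. This proves the claim.

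We have shown that
$$
\int_E(\xi\tilde L+\eta\tilde A)^{2n+1}=(-1)^{k+1}N\,\xi^{2n-2k}\eta^{2k+1}+O(\eta^{2k+2}),\qquad N>0.
$$
On the plane spanned by $L$ and $A$ both sides of (\ref{J}) are divisible by $\eta^3$. Since $q(L)\neq0$, they are equal there. The lemma follows because $(\beta,\xi L+\eta A)=\eta(\beta,A)$. $\Box$

\paragraph{4.4. Modularity.}
Since $b\geq7$, two applications of Meyer's theorem split off two hyperbolic planes from $V$. So there is always an even lattice $M\subset V$ containing $U\oplus U$. In all known examples one may take $M=H^2(X,\Z)$. Let $\Gamma$ be as in Assumption~\ref{ass}, put $\Gamma_0=\Gamma\cap\Mon$, and define
$$
\overline m_k(\beta)=\frac1{[\Gamma:\Gamma_0]}\sum_{g\in\Gamma_0\backslash\Gamma}m_k(g\beta).
$$
If $\Gamma\subset\Mon$, then $\overline m_k=m_k$.

\begin{theorem}\label{main}
Let $X$ be a compact irreducible hyperk\"ahler manifold of dimension $2n$ with $b=b_2(X)\geq7$, and let $M\subset H^2(X,\Q)$ be an even lattice of full rank containing $U\oplus U$. For each $k=1,\ldots,n$ there is a unique weakly holomorphic modular form $F_k$ of weight $1-2k-b/2$ for $\rho_M$ whose coefficients satisfy
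\begin{equation}\label{formula}
\overline m_k(\beta)=\sum_{d\geq1}d^{2k+1}c_k(d\beta)
\end{equation}
for every primitive $\beta\in M^\vee$ of negative square.

If $X$ has a wall class, then some $F_j$ is non-zero. If $\Gamma\subset\Mon$ and there is a wall of index $k$, then $F_j\neq0$ for some $j\geq k$.
\end{theorem}

\pf Let $\cW$ be the set of $\Gamma$-translates of the wall classes which are primitive in $M^\vee$. Their squares are bounded, since $M^\vee$ is commensurable with $H^2(X,\Z)$. So Assumption~\ref{ass} holds. Restrict $\kappa_k$ to $H^2_{\Gamma_0}(D_\cW;\cH^{2k+1})$, apply the transfer from $\Gamma_0$ to $\Gamma$, and divide by the index. The resulting class has residues $\overline m_k(\beta)h_{2k+1}(\beta)$. Theorem~\ref{H2} with $\ell=2k+1$ gives $F_k$.

Let $\beta$ be a wall class, and let $k$ be the least index of a wall in the orbit $\Gamma\beta$. By Lemma~\ref{sign}, the numbers $(-1)^{k+1}u_k(g\beta)$ are non-negative and not all zero. So their average is non-zero. Let $j\geq k$ be the largest integer for which the average $\overline u_j(\beta)$ is non-zero. Then $\overline m_j(\beta)=\overline u_j(\beta)\neq0$, and hence $F_j\neq0$. If $\Gamma\subset\Mon$, then all vectors of the orbit have the same $u_j$, and so the same index. $\Box$

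\begin{corollary}\label{bound}
Suppose that $b\geq7$, that $M=H^2(X,\Z)$ is even and contains $U\oplus U$, and that $X$ has a wall class.
\begin{itemize}
\item[(i)] Some wall class $\beta$, primitive in $M^\vee$, has $q(\beta)\leq-(b+2)/12$.
\item[(ii)] If $\Gamma\subset\Mon$ and there is a wall of index $k$, then some such $\beta$ has $q(\beta)\leq-(b+4k-2)/12$.
\item[(iii)] If all walls are divisorial, then $b\leq22$.
\end{itemize}
For K3 surfaces equality holds in all three statements.
\end{corollary}

\pf Let $F_j\neq0$ have weight $-w$, where $w=2j-1+b/2$, and let $r$ be the least exponent in its Fourier expansion. Suppose that $r>-w/12$. Then $\eta(\tau)^{2w}F_j$, with $\eta$ the Dedekind function, has weight zero for a unitary representation and vanishes at the cusp. This contradicts the maximum principle. So $r\leq-w/12$.

Choose a primitive $\beta$ with $q(\beta)=2r$ and $c_j(\beta)\neq0$. Only the term $d=1$ survives in (\ref{formula}), so $\overline m_j(\beta)\neq0$ and the orbit $\Gamma\beta$ contains a wall class. This gives (i) and (ii).

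If a wall is divisorial with prime exceptional divisor $E'$, then $-2E'/q(E')$ belongs to $M^\vee$ \cite{Ma3}. Its square is $4/q(E')\geq-2$, so the primitive class of the wall has square at least $-2$. Now (iii) follows from (i). $\Box$

\paragraph{4.5. K3 surfaces and their Hilbert schemes.}
In these examples we take $M=H^2(X,\Z)$, and $\Gamma\subset\Mon$ by \cite{Ma1}. We write $t=(\beta,a)$.

For a K3 surface the wall classes are the roots, and $\cX^\pm$ are related by the Atiyah flop. So $J_\beta=t^3$. The form $F_1$ has weight $-12$ and a simple pole with coefficient one, whence
$$
F_1=1/\Delta .
$$

Let $X$ be of $K3^{[n]}$ type, $n\geq2$. Then $b=23$ and $M^\vee/M=\Z/(2n-2)$. By the theta decomposition \cite[\S5]{EZ}, $F_k$ corresponds to a Jacobi form $\phi_k$ of weight $-10-2k$ and index $n-1$. For $x\in M^\vee$, let $\nu(x)$ be a representative of its class with $|\nu(x)|\leq n-1$. By \cite{BM,BHT}, every primitive wall class has a positive multiple $x$ with
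\begin{equation}\label{bm}
q(x)\geq-2-\frac{\nu(x)^2}{2n-2}.
\end{equation}
If a multiple $dx$ satisfies (\ref{bm}), then so does $x$, because $|\nu(dx)|\leq d|\nu(x)|$. If $q(x)<0$ and $c_k(x)\neq0$, take the largest $d$ with $c_k(dx)\neq0$. Then (\ref{formula}) shows that $dx$ has the type of a primitive wall class. So all non-zero coefficients satisfy (\ref{bm}), which means that $\Delta\phi_k$ is a weak Jacobi form of weight $2-2k$ and index $n-1$.

For $k=n$ such a form is a multiple of $\phi_{-2,1}^{\,n-1}$, where $\phi_{-2,1}$ and $\phi_{0,1}$ are the standard generators \cite[\S9]{EZ}. The multiple is fixed by the Mukai flop of a single $\PP^n$, whose lines have square $-(n+3)/2$ \cite{BM}. This flop is the model $C^\pm$ from the proof of Lemma~\ref{sign}, so $J_\beta=(-1)^{n+1}t^{2n+1}$. We conclude that
$$
\phi_n=\frac{(-\phi_{-2,1})^{n-1}}{\Delta}.
$$
This is the series which Oberdieck \cite{Ob} found, by Gromov--Witten theory, to count the rational curves meeting two fibres of a Lagrangian fibration.

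For $n=2$ there are three kinds of walls, with $q(\beta)=-5/2,\,-2,\,-1/2$. The relation between the two sets of coefficients is $m_2=u_2$ and $m_1=u_1+\frac{10}{29}q(\beta)u_2$. The single equality $J_\beta=-t^5$ for the flop of a plane gives
$$
\phi_2=-\frac{\phi_{-2,1}}{\Delta},\qquad \phi_1=\frac{25}{29}\,\frac{\phi_{0,1}}{\Delta}.
$$
At the three squares above, $\phi_{-2,1}/\Delta$ has coefficients $1,-2,32$ and $\phi_{0,1}/\Delta$ has coefficients $1,10,-40$. Formula (\ref{formula}) now determines the other two walls:
$$
\begin{array}{c|ccc}
q(\beta)&-5/2&-2&-1/2\\ \hline
J_\beta&-t^5&\ 10\,t^3q+2\,t^5\ &\ 40\,t^3q+32\,t^5
\end{array}
$$

The last entry belongs to the Hilbert--Chow contraction of $S^{[2]}$ and can be checked independently. The flopped locus is $\PP(T_S)$, with normal bundle $\mathcal O(-1)\otimes T_S$. Let $a'$ be the component of $a$ orthogonal to $\beta$. Its square on the diagonal $S$ is $4q(a')=4(q+2t^2)$. The usual formula for an ordinary flop gives
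$$
\binom53\, t^3\cdot4(q+2t^2)-2c_2(S)\,t^5=40\,t^3q+32\,t^5,
$$
as the modular forms predict.

\end{document}
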